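# White noise equivalence for nonparametric adaptive experiments

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article shows that fully adaptive experiments with covariates or continuous treatments are asymptotically equivalent to adaptively controlled Gaussian white noise. Outcomes follow a smooth parametric model whose parameter is an unknown $s$-Hölder function of a $d$-dimensional design point. If $s>d/2$, each experiment can simulate the other in real time. The simulator uses the assignment rules that the policy requests, together with a vanishing fraction of additional observations. Its total variation error vanishes uniformly over all policies and over the whole Hölder ball. The threshold is sharp: if $s\le d/2$, no constant multiple of the sample size suffices. If $s\ge 6d$, no additional observations are needed. As consequences, minimax constants for estimation, policy choice and in-sample regret under truncated losses coincide with those of the Gaussian experiment, and anytime-valid tests transfer between the two.

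## 1. Introduction

Many adaptive experiments have more than a few arms with unknown means. A contextual bandit tailors its assignments to user characteristics, and a dose-finding trial or pricing experiment chooses from a continuum of treatments. The unknown object is then a function, and the design reacts to what has been learned about that function (see, e.g., Perchet and Rigollet, 2013).

The Gaussian limit theory for adaptive experiments does not reach these problems. Adusumilli (2026) shows that a fully adaptive experiment with finitely many arms is represented in the limit by Brownian signals and an allocation process. That representation is a weak limit of the score and allocation processes, and it holds in an $n^{-1/2}$-neighborhood of a known finite-dimensional parameter. Much more is known for non-adaptive data. Since Brown and Low (1996) and Nussbaum (1996), nonparametric experiments have been approximated by Gaussian white noise globally and in total variation.

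This article proves such a theorem for adaptive experiments. We construct two simulators, one turning white noise into actual observations and the other doing the reverse. Neither knows the unknown function or the policy. Each answers a request before seeing the next one and, after a short pilot, samples only from the requested design, at $1+o(1)$ times the requested intensity. They therefore preserve the joint distribution of all data and assignments, and with it stopping times, terminal decisions and in-sample welfare. The construction works when $s>d/2$, so adaptivity does not raise the classical smoothness threshold.

The usual tools are unavailable here. The couplings behind the classical theorems act on sums over the whole sample, whereas an adaptive policy needs each outcome before it makes the next assignment. The stack-of-rewards device does not help either, because no design point need ever be sampled twice. We instead keep a hidden reserve of Gaussian information and exchange observations against it one at a time.

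In one respect the result is weaker than its classical counterparts. For $d/2<s<6d$ it compares sample sizes $n$ and $n+o(n)$, and we do not know whether the additional observations can be dropped. They do not affect the constants studied in our applications.

### 1.1. Related literature

The closest work is Adusumilli (2026), which builds on Le Cam's (1979) treatment of stopping rules and on the representation theorem of Hirano and Porter (2023) for batched experiments. Higbee (2026) gives a related representation that allows continuous treatments. These results are local and finite-dimensional. Fan and Glynn (2021), Kuang and Wager (2024) and Adusumilli (2025) study diffusion limits of bandit problems. Shen et al. (2026) obtain a convolution theorem for designs that satisfy a stability condition, and Li and Liu (2026) rank experiments under sequential sampling by their Kullback–Leibler divergences. We require neither localization nor stability, but our smoothness condition on the outcome model is stronger than quadratic mean differentiability.

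For non-adaptive designs, Grama and Nussbaum (1998) treat non-Gaussian regression, Brown et al. (2002) random designs, and Reiß (2008) multivariate Gaussian regression with $s>d/2$. Our lower bound adapts the counterexample of Brown and Zhang (1998). Grama and Neumann (2006) and Dalalyan and Reiß (2007) allow dependent designs, but these are generated by an ergodic process and are not under the statistician's control. Comparisons between different sample sizes appear in Low and Zhou (2007) and Axelrod et al. (2024).

The proof borrows several devices. Splitting a Gaussian observation into independent parts is classical and is now often called data fission (Leiner et al., 2025). Brennan et al. (2018) use rejection sampling to map one statistical model to another. The use of a resource that is borrowed and then returned resembles catalysis in quantum information (Jonathan and Plenio, 1999). Our online predictor follows the layering idea of Auer (2002).

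## 2. Adaptive experiments, Designs and Simulators

### 2.1. An illustrative example

Users arrive at a website with characteristics $w$, uniformly distributed on $[0,1]^d$. A user who is shown variant $a\in\{1,2\}$ clicks with unknown probability $p_a(w)\in[0.01,0.99]$. Before each arrival, an algorithm uses the past data to choose assignment probabilities $\pi(a\mid w)$.

Set $f(a,w)=2\arcsin\sqrt{p_a(w)}$. In the Gaussian counterpart of this experiment, applying the rule $\pi$ for a length of time $\Delta$ reveals
$$Z(a,dw)=\Delta\,\pi(a\mid w)f(a,w)\,dw+\sqrt{\Delta\,\pi(a\mid w)}\;W_a(dw),\qquad a=1,2,$$
where $W_1,W_2$ are fresh, independent white noises. Our main result says that one user is asymptotically worth one unit of time, whatever the algorithm and however irregular its rules $\pi$.

### 2.2. General setup

Let $\mathcal X=\{1,\dots,K\}\times[0,1]^d$, with $K\ge1$ fixed. The outcome at $x\in\mathcal X$ has law $P_{f(x)}$. Here $\{P_\theta:\theta\in\Theta\}$ is a known model with positive densities $p_\theta$ on a standard Borel space, $\Theta\subset\mathbb R^k$ is compact, and $f$ is unknown.

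A *design* is a probability measure on $\mathcal X$, and the decision-maker has a menu $\mathcal D$ of designs. In the *actual experiment* $\mathcal E_n$ there are at most $n$ rounds. In round $i$, a policy selects $\nu_i\in\mathcal D$ as a measurable function of the past data and an exogenous randomization. It then observes one unit $(X_i,Y_i)$, where $X_i\sim\nu_i$ and $Y_i\mid X_i\sim P_{f(X_i)}$.

The *contextual menu* consists of all designs $\pi(a\mid w)\mu(dw)$, for a known covariate distribution $\mu$. Continuous treatments are covered by menus that let the decision-maker set some or all coordinates of $x$.

**Assumption 1.** (i) There are constants $0<c\le C$ such that $c|\theta-\vartheta|\le\|P_\theta-P_\vartheta\|_{TV}\le C|\theta-\vartheta|$ on $\Theta$.

(ii) There are $c_0>0$, a function $M(y)$ with $\sup_\theta E_\theta M^q<\infty$ for every $q$, and jointly measurable scores $\psi_\vartheta(y)\in\mathbb R^k$, such that $E_\vartheta\psi_\vartheta=0$, $E_\vartheta\psi_\vartheta\psi_\vartheta^\top=I_k$, $|\psi_\vartheta|\le M$, and
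$$\left|\ln(p_\theta/p_\vartheta)-(\theta-\vartheta)^\top\psi_\vartheta\right|\le M|\theta-\vartheta|^2\qquad\text{whenever }|\theta-\vartheta|\le c_0 .$$

Unit information is a choice of parametrization. For a scalar parameter it is achieved by the variance-stabilizing transformation, as in the example. Assumption 1 thus covers the Bernoulli, Poisson, exponential, Gaussian and Cauchy location models on compact intervals interior to their parameter ranges.

For a vector parameter $\xi$ with score $\dot\ell$ and smooth, nonsingular information $I(\xi)$, Nash's (1956) theorem gives a smooth embedding $\xi\mapsto\theta\in\mathbb R^k$ whose Jacobian $G$ satisfies $G^\top G=I(\xi)$. One then appends an independent standard normal vector $Z_0$ to the outcome and takes
$$\psi=GI(\xi)^{-1}\dot\ell+\big(I_k-GI(\xi)^{-1}G^\top\big)Z_0 .$$

**Assumption 2.** (i) The parameter space $\mathcal F$ is the set of all $f:\mathcal X\to\Theta$ such that, on each of the $K$ cubes, the derivatives of orders $1,\dots,\lceil s\rceil-1$ are bounded by $L$, and those of order $\lceil s\rceil-1$ are Hölder continuous with exponent $s+1-\lceil s\rceil$ and constant $L>0$.

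(ii) The menu contains a design $\nu_0$ whose Lebesgue density is bounded above and away from zero.

Only the pilot design $\nu_0$ is restricted. In particular, there is no overlap condition on the policy.

### 2.3. The limit experiment

In the *white noise experiment* $\mathcal G_n$, a policy makes successive requests $(\nu_i,\Delta_i)$, with $\nu_i\in\mathcal D$, $\Delta_i\ge0$ and $\sum_i\Delta_i\le n$. After each request it observes an $\mathbb R^k$-valued Gaussian process $Z_i$, indexed by Borel sets. Conditionally on the past,
$$E\,Z_i(A)=\Delta_i\int_Af\,d\nu_i,\qquad \operatorname{Cov}\big(Z_i(A),Z_i(A')\big)=\Delta_i\,\nu_i(A\cap A')\,I_k .$$
We call $f$ the drift. Each policy makes a bounded number of requests, but none of our estimates depends on that bound. The design may therefore be revised on an arbitrarily fine time grid.

In either experiment, the *transcript* consists of the policy's randomization, its requests and the answers. For measurable $r:\mathcal X\to[0,1]$, the *cost* of a run is
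$$R(r)=\sum_i\Delta_i\int r\,d\nu_i ,$$
with $\Delta_i=1$ in the actual experiment. Taking $r\equiv1$ gives the sample size, and taking $r$ to be the instantaneous regret gives the in-sample regret.

**Definition 1.** A *simulator* of one experiment from another is a randomized procedure that depends on neither $f$ nor the policy. It receives requests for the first experiment one at a time. It may make requests of its own to the second, and it must answer each request before receiving the next.

**Definition 2.** The *deficiency* $\mathsf d(\mathcal A,\mathcal B)$ is the infimum of all $u$ with the following property. For every policy in $\mathcal B$, there are a policy in $\mathcal A$ and a randomized function of its transcript whose law is within $u$ of the law of the $\mathcal B$-transcript, in total variation, for all $f\in\mathcal F$.

When there is no choice of design, this is Le Cam's deficiency.

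## 3. Asymptotic equivalence of experiments

### 3.1. The main result

**Theorem 1.** *Suppose Assumptions 1 and 2 hold with $s>d/2$. Fix $\beta\in(0,1)$ and set*
$$\omega=\beta\,\frac{2s-d}{2s+d},\qquad \varepsilon=3n^{-\omega/10}.$$
*There is a constant $C$ such that, for all large $n$, there exist a simulator of $\mathcal E_n$ from white noise and a simulator of $\mathcal G_n$ from actual observations with the following properties, for every $f\in\mathcal F$ and every policy.*

*(i) The law of the simulated transcript is within $Cn^{-\omega/135}$ of the law of the true transcript, in total variation.*

*(ii) Each simulator first spends a budget of $\lceil n^\beta\rceil$ on $\nu_0$ and afterwards uses only the design currently requested. The first runs it for time $1+4\varepsilon$ per round. The second draws, on average, $1+4\varepsilon$ units from it per unit of requested time.*

*(iii) For each measurable $r:\mathcal X\to[0,1]$, let $R(r)$ be the cost of the simulated transcript and $R'(r)$ the cost that the simulator incurs. With probability at least $1-1/n$,*
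$$R(r)-n^\beta\le R'(r)\le(1+6\varepsilon)R(r)+3n^\beta .$$

The proof is in Appendix A and rests on three observations.

First, a single Bernoulli outcome cannot be made Gaussian without losing a constant share of its information. However, its score plus a Gaussian score of much larger information $\lambda$ is nearly Gaussian. A rejection step turns this sum into a Gaussian observation of information $\lambda+1-o(1)$, and a similar step runs in reverse. If $f(x)$ is known to accuracy $\delta$, the squared Hellinger error is of order $\delta^4$, up to a power of $\lambda$.

Second, the $\lambda$ units of Gaussian information are returned after each exchange, so they are needed only once. They must, however, be available at every point that the policy might choose. After the pilot, the unknown remainder of $f$ can be written as $\Phi(x)^\top h$ with bounded features $\Phi$ and a very short vector $h$. Pure noise is then indistinguishable from a Gaussian observation of $h$ with precision of order $\lambda$, and it can serve as the initial reserve.

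Third, the fourth powers of the errors made in predicting $f$ have a small sum along every sequence of design points. The second and third observations both come from the convergence of $\sum_j2^{jd}2^{-2js}$, which is the condition $s>d/2$.

### 3.2. The smoothness threshold

**Theorem 2.** *Suppose Assumptions 1 and 2 hold.*

*(i) If $s>d/2$, there is $c>0$ such that, with $m_n=n+\lceil n^{1-c}\rceil$,*
$$\mathsf d(\mathcal G_{m_n},\mathcal E_n)\to0\qquad\text{and}\qquad \mathsf d(\mathcal E_{m_n},\mathcal G_n)\to0 .$$

*(ii) Let $s\le d/2$, let $\Theta\subset\mathbb R$ be a nondegenerate interval, and let $\mathcal D$ be the contextual menu with uniform covariates. Then $\liminf_n\mathsf d(\mathcal E_{bn},\mathcal G_n)>0$ for every positive integer $b$.*

*(iii) If $s\ge6d$, then (i) holds with $m_n=n$.*

## 4. Application 1: Estimation and policy choice

Let $T$ be a decision taken at the end of the experiment, with loss $\ell(T,f)\ge0$. Examples are an estimate of a conditional treatment effect under sup-norm loss and a treatment rule judged by out-of-sample regret. For a regularly varying rate $a_n$ and a truncation level $\tau<\infty$, define
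$$V_n(\mathcal E)=\inf\ \sup_{f\in\mathcal F}E_f\min\{\tau,\ell(T,f)/a_n\},$$
where the infimum is over both policies and decision rules in $\mathcal E_n$. Define $V_n(\mathcal G)$ likewise.

**Corollary 1.** *Under the conditions of Theorem 1, $V_n(\mathcal E)$ and $V_n(\mathcal G)$ have the same lower limit and the same upper limit.*

The optimal constant, and hence the value of adaptivity, can therefore be computed in white noise. A Gaussian procedure that attains the constant also attains it on actual data when it is run through the simulator.

## 5. Application 2: In-sample regret

Let $r_f(x)\in[0,1]$ be the welfare lost by sampling at $x$. In the illustrative example, $r_f(a,w)=\max_{a'}p_{a'}(w)-p_a(w)$. In this section policies must use their entire budget.

**Corollary 2.** *Suppose the conditions of Theorem 1 hold, $\tau<\infty$, and $a_n\ge n^c$ for some $c>0$. For every policy in one of $\mathcal E_n,\mathcal G_n$, with regret $R(r_f)$, there is a policy in the other, with the same horizon $n$ and regret $R''(r_f)$, such that*
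$$E_f\min\{\tau,R''(r_f)/a_n\}\le E_f\min\{\tau,R(r_f)/a_n\}+o(1),$$
*uniformly over $f\in\mathcal F$ and over policies.*

In particular, the truncated and normalized minimax regrets of the two experiments differ by $o(1)$. The same holds for Bayes regrets under any sequence of priors on $\mathcal F$.

## 6. Application 3: Anytime-valid inference

Let $\mathcal F_0\subset\mathcal F$ be a null hypothesis, possibly composite. A sequential test may reject after any step, on the basis of the transcript so far. Following the any-time and any-experiment requirement of Adusumilli (2026), we say that it has level $\alpha$ if the probability of ever rejecting is at most $\alpha$ for every $f\in\mathcal F_0$ and every policy.

**Corollary 3.** *Under the conditions of Theorem 1, a level $\alpha$ test for either experiment has level at most $\alpha+Cn^{-\omega/135}$ when it is applied to the simulated transcript. At every $f\in\mathcal F$, the law of its rejection time changes by at most $Cn^{-\omega/135}$ in total variation.*

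The policy must act on the simulated data. The corollary does not provide a way to reanalyze an experiment that was run without the simulator.

## 7. Conclusion

Above the smoothness threshold $d/2$, nonparametric adaptive experiments and controlled white noise can be exchanged at a rate tending to one, uniformly over policies and with the allocations preserved. At or below the threshold, this fails at every finite rate. Design problems with covariates or continuous treatments can thus be studied in a single Gaussian model. Two questions remain open: equivalence at equal sample sizes for $d/2<s<6d$, and the case of an unknown covariate distribution.

## Appendix A. Proof of Theorem 1

We construct the two simulators and compare each with an ideal version that knows $f$ and produces answers with exactly known laws. Lemmas 1–4 are stated and proved in Appendix C.

Constants $c,C$ depend only on $s,d,K,L,\beta,\nu_0$ and the outcome model, and $n$ is large. Write $H^2(P,Q)=\frac12\int(\sqrt{dP}-\sqrt{dQ})^2$. Two Gaussian laws with the same covariance, at Mahalanobis distance $t$, satisfy $H^2\le t^2/8$. Set
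$$\lambda=n^{2\omega/9},\qquad \eta=\lambda^{-1.45},\qquad\rho=1-\eta .$$
Then $n^{-\omega}=\lambda^{-4.5}$, $\varepsilon=3\lambda^{-0.45}$, and
$$\lambda+1-\varepsilon\le\rho^2(\lambda+1)\le\rho^{-2}(\lambda+1)\le\lambda+1+\varepsilon. \tag{A.1}$$

### Step 1: The pilot.

The cells of level $j$ are the $K2^{jd}$ dyadic cubes of side $2^{-j}$. Put $b_j=2^{-js}$. "Polynomial" will mean a polynomial of degree less than $s$.

On a cell $Q$, let $\mathbf p_Q(x)\in\mathbb R^{m}$ be the vector of monomials in the coordinates that rescale $Q$ to the unit cube, so that $|\mathbf p_Q|^2\le m$. For polynomials on $Q$, the supremum, the mean absolute value and the norm of the coefficients are equivalent, uniformly in $Q$. Let $T_jf$ be the cellwise Taylor polynomial at level $j$. Its coefficients are bounded and $\|f-T_jf\|_\infty\le Cb_j$.

Let $n_0=\lceil n^\beta\rceil$, and define $j_0$ by $2^{j_0}\le(n_0/\ln n)^{1/(2s+d)}<2^{j_0+1}$. Write $b=b_{j_0}$. Because $s>d/2$,
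$$n_02^{-j_0d}\ge b^{-2}\ln n,\qquad\qquad b^2\le\sum_{j\ge j_0}2^{jd}b_j^2\le Cn^{-\omega}\ln n. \tag{A.2}$$
We claim that, in either experiment, a budget of $n_0$ spent on $\nu_0$ yields a level-$j_0$ piecewise polynomial $\hat f$ such that
$$\|\hat f-f\|_\infty\le C_1b\qquad\text{with probability at least }1-1/n. \tag{A.3}$$

In white noise, use least squares in $L^2(\nu_0)$ on each cell. The bias is $O(b)$. By (A.2), the coefficients are Gaussian with standard deviation $O(b/\sqrt{\ln n})$. A union bound gives (A.3).

With actual observations, every cell $Q$ receives at least $cb^{-2}\ln n$ units, except with probability $O(n^{-2})$. Taylor approximation shows that the restrictions of $\mathcal F$ to $Q$ have a $Cb$-net in sup-norm consisting of at most $n^C$ members of $\mathcal F$.

Apply the minimum distance estimator to this net. Its total variation error is at most three times that of the best candidate, plus a constant times the largest empirical deviation over the sets on which one candidate density exceeds another (Devroye and Lugosi, 2001, Chapter 6). By Hoeffding's inequality and Assumption 1(i), with probability at least $1-n^{-3}$ the selected $g$ is such that $|f-g|$ has mean $O(b)$ on $Q$. Since $f-g$ is uniformly within $O(b)$ of a polynomial, $\sup_Q|f-g|=O(b)$. Taking $\hat f=T_{j_0}g$ on $Q$ and a union bound over cells gives (A.3).

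From now on we condition on pilot data for which the bound in (A.3) holds.

### Step 2: A linear representation with a short coefficient vector.

Let $J$ be the first level with $b_J\le n^{-2}$, and put $\tilde f=T_Jf$. Then
$$\tilde f-\hat f=(T_{j_0}f-\hat f)+\sum_{j_0<j\le J}(T_jf-T_{j-1}f).$$
On each cell of level $j$, the level-$j$ term is a polynomial with coefficients $O(b_j)$.

Let $\phi(x)$ stack the vectors $\mathbf p_Q(x)\mathbb 1\{x\in Q\}/\sqrt{m(J+1)}$ over all cells of levels $j_0,\dots,J$. Put $\Phi(x)=\phi(x)\otimes I_k$. This is a $D\times k$ matrix with $D\le n^C$ and operator norm at most one. By (A.2), there is $h\in\mathbb R^D$ such that
$$\tilde f(x)=\hat f(x)+\Phi(x)^\top h,\qquad|h|^2\le Cn^{-\omega}\ln^2n,\qquad\|f-\tilde f\|_\infty\le Cn^{-2}. \tag{A.4}$$
Write $\Gamma_x=\Phi(x)\Phi(x)^\top$ and $\Gamma_\nu=\int\Gamma_x\,\nu(dx)$. Both lie between $0$ and $I_D$.

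### Step 3: The reserve.

A *signal of precision* $B\succeq0$ is a vector with law $N(Bh,B)$. The following operations do not require knowledge of $h$.

*Deposit.* The sum of two independent signals is a signal whose precision is the sum of their precisions.

*Withdrawal.* Let $S$ have precision $B\succ0$, and let $0\preceq A\preceq B$. Put $S_1=AB^{-1}S+\xi$, where $\xi\sim N(0,A-AB^{-1}A)$ is independent of $S$. Computing means and covariances shows that $S_1$ and $S-S_1$ are independent signals of precisions $A$ and $B-A$.

*Conversion.* By sufficiency, a signal of precision $t\Gamma_x$ can be turned into an observation $N(\tilde f(x),t^{-1}I_k)$, and conversely. Likewise, a signal of precision $\Delta\Gamma_\nu$ can be turned into an answer $Z$ to the request $(\nu,\Delta)$ with drift $\tilde f$, and conversely. The sufficient statistic in the latter case is $\int\Phi\,(dZ-\Delta\hat f\,d\nu)$.

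Each simulator maintains a reserve $(S,B)$ and applies these operations to it, whether or not $S$ is truly a signal. It opens the reserve with $B=4\lambda I_D$ and pure noise $S\sim N(0,4\lambda I_D)$. If a withdrawal of precision $A$ would violate $B-A\succeq I_D$, the simulator first *refills* the reserve by adding an independent copy of the opening pair.

### Step 4: The simulators.

Each time a point $X_i$ is drawn, the simulator computes the prediction $\vartheta_i\in\Theta$ of Lemma 4 from its earlier *training observations*. Put $\theta_i=f(X_i)$ and $\delta_i=\tilde f(X_i)-\vartheta_i$. Lemma 4, (A.2) and (A.4) show that, surely,
$$|\delta_i|\le Cb\le\lambda^{-2},\qquad|\theta_i-\vartheta_i-\delta_i|\le Cn^{-2}\le\lambda^{-4}.$$
Lemma 1 therefore applies. After known affine transformations, its three laws have the following meanings:

- $Q^+$ is an observation of $\tilde f(X_i)$ with precision $\rho^{-2}(\lambda+1)$.
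- $Q^-$ is such an observation with precision $\rho^2(\lambda+1)$.
- $Q^0$ is such an observation with precision $\lambda$, together with an independent outcome from $P_{\theta_i}$.

*Simulating $\mathcal E_n$.* On the request $\nu_i$:

1. Run $\nu_i$ in white noise for time $1+4\varepsilon$, and deposit the result.
2. Draw $X_i\sim\nu_i$ and withdraw precision $\rho^{-2}(\lambda+1)\Gamma_{X_i}$.
3. Apply the kernel $\kappa$ of Lemma 1 from $Q^+$ to $Q^0$. Deposit the Gaussian part of the output, and call the other part $Y_i$.
4. Withdraw $\varepsilon\Gamma_{X_i}$ and convert it into a training observation $z_i$.
5. Return $(X_i,Y_i)$.

*Simulating $\mathcal G_n$.* By splitting requests and adding the answers, we may assume $\Delta_i\le1/2$. On the request $(\nu_i,\Delta_i)$:

1. Toss a coin with success probability $(1+4\varepsilon)\Delta_i$. On failure, go to item 5.
2. Draw an actual unit $(X_i,Y_i)$ from $\nu_i$ and withdraw precision $\lambda\Gamma_{X_i}$.
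3. Apply the kernel $\kappa$ from $Q^0$ to $Q^-$, and deposit the output.
4. Withdraw $\varepsilon\Gamma_{X_i}$ and convert it into a training observation $z_i$.
5. Withdraw $\Delta_i\Gamma_{\nu_i}$, convert it into an answer $Z_i$, and return it.

Part (ii) of the theorem holds by construction. Part (iii) is immediate for the first simulator. For the second, apply Lemma 3 in dimension one, with $v=\lambda/2\le n^\beta$, to the coin indicators multiplied by $\int r\,d\nu_i$. The claim follows because $(1-\varepsilon)(1+4\varepsilon)\ge1$ and $(1+\varepsilon)(1+4\varepsilon)\le1+6\varepsilon$.

### Step 5: The ideal system.

Fix $f$ and a policy. The *ideal system* differs from the simulator in three ways:

- The reserve is opened and refilled with true signals of precision $4\lambda I_D$.
- The kernel $\kappa$ is replaced by the kernel $\kappa^*$ of Lemma 1.
- Any white noise observed after the pilot has drift $\tilde f$.

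Let $\mathbb P^*$ denote its law. The *record* consists of the pilot data, the transcript, the coins, the points $X_i$ and the training observations generated so far. It excludes $S$ and the internal variables of the exchanges. Both $B$ and $\vartheta_i$ are functions of the record.

We claim that under $\mathbb P^*$, conditionally on the record, $S$ is always a signal of precision $B$. This holds when the reserve is opened. It is preserved by refills and deposits of fresh white noise. It is also preserved when a coin or a point $X_i$ is drawn, since these are conditionally independent of $S$.

A withdrawal is conditionally independent of what remains. The claim is therefore preserved when the withdrawn signal is converted into $z_i$ or $Z_i$ and added to the record.

In an exchange, the input to $\kappa^*$ has exactly the source law of Lemma 1 and is independent of the remaining reserve. The output thus has exactly the target law and is also independent of the remaining reserve. Depositing its Gaussian part gives a signal of the stated precision. When the target is $Q^0$, the outcome $Y_i$ is independent of that Gaussian part, so it may be added to the record. This proves the claim.

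The same argument has two further consequences.

First, given the record, each answer has the conditional law prescribed by the target experiment. The ideal transcript therefore has the law of the $\mathcal E_n$-transcript under $f$ in the first case, and of the $\mathcal G_n$-transcript with drift $\tilde f$ in the second.

Second, $z_i=\tilde f(X_i)+\varepsilon^{-1/2}\xi_i$, where $\xi_i$ is standard normal given the preceding record. The conditional laws of the other entries of the record do not involve the $\xi_i$. Hence the $\xi_i$ are independent standard normal vectors given the entire sequence of coins and points. The expected number of points is at most $2n$, so Lemma 4, (A.2) and (A.4) give
$$\mathbb E^*\sum_i\big(|\delta_i|^4+|\theta_i-\vartheta_i-\delta_i|^2\big)\le C\varepsilon^{-2}n^{-\omega}\ln^2n\le C\lambda^{-3.6}\ln^2n. \tag{A.5}$$

### Step 6: Refills are unlikely.

Let $A_i=\Gamma_{X_i}$ if a point is drawn at request $i$, and $A_i=0$ otherwise. Its conditional mean is $\Gamma_{\nu_i}$ for the first simulator and $(1+4\varepsilon)\Delta_i\Gamma_{\nu_i}$ for the second. By (A.1), after any number of completed requests we have, respectively,
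$$B\succeq4\lambda I_D+(1+4\varepsilon)\sum_i\Gamma_{\nu_i}-(1+2\varepsilon)\sum_iA_i,$$
$$B\succeq4\lambda I_D+(1-2\varepsilon)\sum_iA_i-\sum_i\Delta_i\Gamma_{\nu_i}.$$

Apply Lemma 3 with $v=\lambda/2$. For small $\varepsilon$,
$$(1+2\varepsilon)(1+\varepsilon)\le1+4\varepsilon,\qquad(1-2\varepsilon)(1-\varepsilon)(1+4\varepsilon)\ge1 .$$
So $B\succeq3\lambda I_D$ after every request, except with probability $2De^{-\varepsilon\lambda/2}\le1/n$. The withdrawals within one request total at most $(\lambda+3)I_D$. A refill therefore occurs with $\mathbb P^*$-probability at most $1/n$.

### Step 7: Completing the proof.

Regard the simulator and the ideal system, each interacting with the policy, as two sequences of kernels acting on all variables, including the hidden ones. Let $\mathcal H$ be the sum of the squared Hellinger distances between corresponding kernels.

Opening the reserve contributes at most $\lambda|h|^2/2$ to $\mathcal H$. Changing the drift from $f$ to $\tilde f$ contributes at most $Cn^{-3}$. Under $\mathbb P^*$ the input to each exchange has the exact source law. By Lemma 1 and (A.5), the exchanges therefore contribute in expectation at most
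$$C\lambda^{3.49}\lambda^{-3.6}\ln^2n+2nC_q\lambda^{-q}.$$
Taking $q$ large, all contributions other than refills have total expectation at most $\lambda^{-0.1}$.

Now use Lemma 2 with $u=\lambda^{-1/15}$. By Markov's inequality and Step 6, the two systems are within
$$1/n+\lambda^{-1/30}+2\sqrt2\,\lambda^{-1/30}$$
in total variation.

For the second simulator, it remains to change the drift of the target from $\tilde f$ back to $f$. By (A.4) and Lemma 2, this costs $O(n^{-3/2})$. Failure of the pilot adds $1/n$. Since $\lambda^{-1/30}=n^{-\omega/135}$, part (i) follows. ∎

## Appendix B. Proofs of the remaining results

### B.1. Proof of Theorem 2

**Part (i).** Apply Theorem 1 with $\beta=1/2$ and $r\equiv1$, and take $c<\omega/10$. Stop the simulator if it would exceed the budget $m_n$. For large $n$ this has probability at most $1/n$.

**Part (ii).** Fix a large constant $A$. Choose odd integers $l$ such that $N=l^d$ satisfies $N/n\to A$, and divide $[0,1]^d$ into $N$ equal cubes. Let $g\neq0$ be a smooth function supported inside the unit cube, with $|g|\le1$, and let $g_j$ be its rescaled copy on cube $j$. Let $\theta^\circ$ be interior to $\Theta$. For $\sigma\in\{-1,1\}^N$, set
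$$f_\sigma(1,w)=\theta^\circ+c_1N^{-1/2}\sum_j\sigma_jg_j(w),$$
and set $f_\sigma=\theta^\circ$ on the other arms. Since $s\le d/2$, we have $N^{-1/2}\le l^{-s}$. Hence $f_\sigma\in\mathcal F$ for a small $c_1$ that does not depend on $A$.

Draw $\sigma$ uniformly, and consider the task of guessing a majority of its signs correctly.

In $\mathcal G_n$, assign everyone to arm 1 and guess the sign of $\int g_j\,(dZ-n\theta^\circ dw)$. The guesses are correct independently, each with probability $F(c_1\|g\|_2\sqrt n/N)$, where $F$ is the standard normal distribution function. By the central limit theorem, the success probability tends to $F(c_2/\sqrt A)$, where $c_2=c_1\|g\|_2\sqrt{2/\pi}$.

In $\mathcal E_{bn}$, reveal the covariate and the arm-1 outcome of every unit. Any policy can be run on these data, because the laws of the other arms are known. Given the data, the signs are independent. Let $\frac12+e_j$ be the larger of the two posterior probabilities for $\sigma_j$. Given the covariates, the mean of $2e_j$ is the total variation distance between the two possible laws of the outcomes in cube $j$. Assumption 1(i) and subadditivity give $E\sum_je_j\le Cbn/\sqrt N$.

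Conditionally on the data, the number of correct guesses is stochastically dominated by a $\mathrm{Binomial}(N,\frac12)$ variable plus an independent sum of $\mathrm{Bernoulli}(2e_j)$ variables. The binomial law has no atom larger than $N^{-1/2}$. The success probability is thus at most
$$\frac12+\frac{2E\sum_je_j}{\sqrt N}\le\frac12+\frac{2Cb}{A}+o(1).$$
For large $A$ this is smaller than $F(c_2/\sqrt A)$ by a positive constant. That constant bounds the lower limit of the deficiency from below.

**Part (iii).** Let $e\asymp n^{-c}$ with $d/(2s+d)<c<1$. We first show that $\mathsf d(\mathcal G_n,\mathcal G_{(1+e)n})\to0$.

Spend time $en$ on $\nu_0$. As in Step 1, this gives $\hat f$ with
$$\|\hat f-f\|_\infty\le C\big(\ln n/(en)\big)^{s/(2s+d)},$$
except with probability $1/n$. Put $t=(1-e)/(1+e)$. Answer a request $(\nu,\Delta)$ by observing $(\nu,t\Delta)$ and adding an independent, artificially generated answer to $(\nu,(1-t)\Delta)$ with drift $\hat f$. The total time used is at most $n$.

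The answer has the correct covariance and drift $tf+(1-t)\hat f$. Since $1-t\le2e$, the squared Hellinger errors sum to at most
$$Ce^2n\|\hat f-f\|_\infty^2\le C\,e\,n^{d/(2s+d)}\ln n\to0 .$$
Lemma 2 gives the claim.

Now let $s\ge6d$, $\beta=0.92$ and $c=0.0775$. Then
$$\frac d{2s+d}\le\frac1{13}<c<\min\{\omega/10,\,1-\beta\}.$$
The overhead in Theorem 1(iii) is therefore $o(en)$. Composing simulations along
$$\mathcal G_n\to\mathcal G_{(1+e)n}\to\mathcal E_n\qquad\text{and}\qquad\mathcal E_n\to\mathcal G_{n/(1+e)}\to\mathcal G_n$$
completes the proof. ∎

### B.2. Proofs of the corollaries

*Corollary 1.* Regular variation gives $a_{m'}/a_n\to1$ whenever $m'/n\to1$. By Theorem 2(i), $V_{m'}(\mathcal G)\le V_n(\mathcal E)+o(1)$ whenever $m'\ge m_n$ and $m'/n\to1$. Choosing $m'$ as a function of $n$ compares the lower limits. Choosing $n$ as a function of $m'$ compares the upper limits. The roles of $\mathcal E$ and $\mathcal G$ may be interchanged. ∎

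*Corollary 2.* Use Theorem 1 with $\beta<c$. Stop the simulator when it has used budget $n$. If it finishes early, spend the remainder on $\nu_0$. Applying part (iii) to $r_f$ and to $r\equiv1$ shows that
$$R''(r_f)\le(1+6\varepsilon)R(r_f)+4n^\beta$$
with probability at least $1-2/n$, where $R(r_f)$ is computed from the simulated transcript. Part (i) replaces its law by the true one, at a cost of $O(\tau n^{-\omega/135})$. ∎

*Corollary 3.* The rejection time is a function of the transcript, so this follows from Theorem 1(i). ∎

## Appendix C. Auxiliary results for the proof of Theorem 1

**Lemma 1 (Exchange).** *Suppose Assumption 1 holds. Let $\lambda$ be large, $\eta=\lambda^{-1.45}$ and $\rho=1-\eta$. For $\vartheta,\theta\in\Theta$ and $\delta\in\mathbb R^k$ with $|\delta|\le\lambda^{-2}$ and $|\theta-\vartheta-\delta|\le\lambda^{-4}$, put*
$$Q^0=N(\lambda\delta,\lambda I_k)\otimes P_\theta,\qquad Q^\pm=N\big(\rho^{\mp1}(\lambda+1)\delta,\,(\lambda+1)I_k\big).$$
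*For each of the source–target pairs $(Q^+,Q^0)$ and $(Q^0,Q^-)$, there are a kernel $\kappa$, depending only on $(\lambda,\vartheta)$, and a kernel $\kappa^*$, depending also on $(\theta,\delta)$, with the following properties. The kernel $\kappa^*$ maps the source exactly to the target. Moreover, for $w$ drawn from the source and every $q>0$,*
$$E\,H^2\big(\kappa(w,\cdot),\kappa^*(w,\cdot)\big)\le C\lambda^{3.49}\big(|\delta|^4+|\theta-\vartheta-\delta|^2\big)+C_q\lambda^{-q}.$$

*Proof.* We call $(\theta,\delta)=(\vartheta,0)$ the null, and write $\psi=\psi_\vartheta(Y)$.

For $(W,Y)\sim Q^0$, let $T=W+\psi$, and define the good set as $\{|T|\le\lambda^{0.51},\ M(Y)\le\lambda^{0.01}\}$. For $Q^\pm$, let $T$ be the observation itself, with good set $\{|T|\le\lambda^{0.51}\}$. By Gaussian tail bounds and the moment condition on $M$, each good set has probability at least $1-C_q\lambda^{-q}$, under both the null and $(\theta,\delta)$.

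Put
$$\zeta=\lambda^{1.02}\big(|\delta|^2+|\theta-\vartheta-\delta|\big),$$
so that $\zeta=o(\eta)$. By Assumption 1(ii), on the good set the likelihood ratio against the null equals
$$1+\gamma\,\delta^\top T+O(\zeta). \tag{C.1}$$
The slope $\gamma$ is $\rho^{-1}$ for $Q^+$, $1$ for $Q^0$, and $\rho$ for $Q^-$. In both pairs, the slope of the target is $\rho$ times that of the source.

We next compare the null densities of $T$, restricted to the good sets. Let $\varphi_t$ be the $N(0,tI_k)$ density, and let $|u|\le\lambda^{0.51}$. For $Q^0$ the restricted density is
$$\varphi_\lambda(u)\,E_\vartheta\Big[\exp\Big(\frac{u^\top\psi}\lambda-\frac{|\psi|^2}{2\lambda}\Big);\,M\le\lambda^{0.01}\Big]=\varphi_\lambda(u)\Big(1-\frac k{2\lambda}+\frac{|u|^2}{2\lambda^2}+O(\lambda^{-1.47})\Big).$$
Here we expanded the exponential to second order. Its argument is at most $2\lambda^{-0.49}M$ in absolute value, and $\psi$ has mean zero and unit covariance. The density $\varphi_{\lambda+1}(u)$, which applies to $Q^\pm$, has the same expansion. The ratio of the two densities is therefore $1+O(\lambda^{-1.47})=1+o(\eta)$.

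Now fix one of the two pairs. Write $\mu,G,T,g$ for the null law, good set, statistic and restricted density of the source, and use primes for those of the target.

Given an input in $G$, *accept* with probability $\rho\,g'(T)/g(T)$. This is at most one by the density comparison. Inputs outside $G$ are rejected. On acceptance, draw the output from $\mu'$ conditioned on $G'$ and on $T'=T$.

By (C.1), accepted outputs form a subprobability measure with $\mu'$-density
$$\rho\,\mathbb 1_{G'}\big(1+\gamma\,\delta^\top T'+O(\zeta)\big),$$
where $\gamma$ is the slope of the source. Let $\Lambda$ be the $\mu'$-density of the target minus this density. The terms linear in $\delta$ cancel, because the target has slope $\rho\gamma$. Thus
$$\Lambda=\eta+O(\zeta)>0\qquad\text{on }G',$$
while off $G'$ the function $\Lambda$ equals the target density. Under the null, $\Lambda$ becomes $\Lambda_0=\eta\mathbb 1_{G'}+\mathbb 1_{G'^c}$. Consequently, with norms in $L^2(\mu')$,
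$$\|\sqrt\Lambda-\sqrt{\Lambda_0}\|^2\le C\zeta^2/\eta+C_q\lambda^{-q}. \tag{C.2}$$

On rejection, let $\kappa^*$ draw from the density proportional to $\Lambda$, and let $\kappa$ draw from the density proportional to $\Lambda_0$. The total probability of rejection is $\int\Lambda\,d\mu'=\|\sqrt\Lambda\|^2$, so $\kappa^*$ produces exactly the target. By joint convexity of $H^2$,
$$E\,H^2(\kappa,\kappa^*)\le\frac12\|\sqrt\Lambda\|^2\left\|\frac{\sqrt\Lambda}{\|\sqrt\Lambda\|}-\frac{\sqrt{\Lambda_0}}{\|\sqrt{\Lambda_0}\|}\right\|^2\le2\|\sqrt\Lambda-\sqrt{\Lambda_0}\|^2 .$$
The result follows from (C.2). ∎

The next lemma is a discrete Hellinger process bound of the kind studied by Kabanov, Liptser and Shiryaev (1986).

**Lemma 2.** *Let $\mathbb P$ and $\mathbb P^*$ be generated by finite sequences of history-dependent kernels $\kappa_t$ and $\kappa_t^*$. Let $\mathcal H=\sum_tH^2(\kappa_t,\kappa_t^*)$, evaluated along the path. For every $u\in(0,1)$,*
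$$\|\mathbb P-\mathbb P^*\|_{TV}\le\mathbb P^*(\mathcal H>u)+2\sqrt{2u}.$$

*Proof.* Let $\mathbb P'$ use $\kappa_t$ as long as the partial sum of $\mathcal H$, including its $t$-th term, is at most $u$, and use $\kappa_t^*$ thereafter. The squared distances between the kernels of $\mathbb P'$ and $\mathbb P^*$ then sum to at most $u$ on every path.

Induction on the number of steps, using $(1-x)(1-(u-x))\ge1-u$ for $0\le x\le u$, shows that the Hellinger affinity of $\mathbb P'$ and $\mathbb P^*$ is at least $1-u$. Hence $\|\mathbb P'-\mathbb P^*\|_{TV}\le\sqrt{2u}$.

Finally, $\mathbb P$ and $\mathbb P'$ agree on $\{\mathcal H\le u\}$. Their distance is therefore at most $\mathbb P'(\mathcal H>u)\le\mathbb P^*(\mathcal H>u)+\sqrt{2u}$. ∎

The following is a standard matrix Chernoff bound (Tropp, 2011).

**Lemma 3.** *Let $A_i$ be adapted $D\times D$ matrices with $0\preceq A_i\preceq I_D$, and let $\bar A_i$ be their conditional means given the past. For $\varepsilon\in(0,1)$ and $v>0$, with probability at least $1-2De^{-\varepsilon v}$, all partial sums satisfy*
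$$(1-\varepsilon)\sum\bar A_i-vI_D\preceq\sum A_i\preceq(1+\varepsilon)\sum\bar A_i+vI_D .$$

*Proof.* Lieb's concavity theorem implies $E\operatorname{tr}e^{U+X}\le\operatorname{tr}e^{U+\ln Ee^X}$ for a fixed symmetric $U$ and a bounded random symmetric $X$ (Tropp, 2011). For real $t$, we have $e^{tA_i}\preceq I_D+(e^t-1)A_i$, and so $\ln E[e^{tA_i}\mid\text{past}]\preceq(e^t-1)\bar A_i$. Therefore
$$\operatorname{tr}\exp\Big(t\sum A_i-(e^t-1)\sum\bar A_i\Big)$$
is a nonnegative supermartingale starting at $D$. Apply Ville's inequality with $t=\pm\varepsilon$, using $e^\varepsilon-1\le\varepsilon(1+\varepsilon)$ and $1-e^{-\varepsilon}\ge\varepsilon(1-\varepsilon)$. ∎

**Lemma 4 (Prediction).** *In the setting of Steps 1 and 2, let $x_1,\dots,x_N$ be any fixed points. Let $z_i=\tilde f(x_i)+\varepsilon^{-1/2}\xi_i$, with independent standard normal $\xi_i$. There is a rule that computes $\vartheta_i\in\Theta$ from $\hat f$, $x_i$ and $(x_l,z_l)_{l<i}$, such that $|\vartheta_i-f(x_i)|\le2C_1b$ whatever the values of the $z_l$, and*
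$$\sum_iE|\vartheta_i-f(x_i)|^4\le C\varepsilon^{-2}\Big(\ln n\sum_{j\ge j_0}2^{jd}b_j^2+Nb_J^4\Big).$$

*Proof.* Each cell $Q$ of level $j\in[j_0,J]$ keeps a list of indices, initially empty, and the matrix
$$V_Q=I_m+\sum_{l\text{ listed}}\mathbf p_Q(x_l)\mathbf p_Q(x_l)^\top .$$
Say that $x_i\in Q$ is *covered* at level $j$ if $\mathbf p_Q(x_i)^\top V_Q^{-1}\mathbf p_Q(x_i)\le b_j^2$. Otherwise, add $i$ to the list of $Q$ after making the prediction. The lists depend only on the points.

Each addition multiplies $\det V_Q$ by more than $1+b_j^2$. A list of length $N_Q$ has $\det V_Q\le(1+N_Q)^m$. Hence
$$N_Q\le Cb_j^{-2}\ln n. \tag{C.3}$$

Let $j_i$ be the finest level at which $x_i$ is covered, and let $Q$ be its cell at that level. Form the preliminary prediction
$$\sum_{l\text{ listed}}w_lz_l,\qquad w_l=\mathbf p_Q(x_i)^\top V_Q^{-1}\mathbf p_Q(x_l).$$
If $x_i$ is covered at no level, use $\hat f(x_i)$ instead and put $j_i=j_0$.

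Let $\vartheta_i$ be a nearest point to the preliminary prediction in the compact set $\{\theta\in\Theta:|\theta-\hat f(x_i)|\le C_1b\}$. By (A.3) this set contains $f(x_i)$; if the pilot has failed and the set is empty, any point of $\Theta$ may be used. The deterministic bound follows, and the projection at most doubles the error.

Suppose $x_i$ is covered at level $j=j_i$, and consider one coordinate of $f$. On $Q$, both $f$ and $\tilde f$ are within $Cb_j$ of a polynomial $\mathbf p_Q^\top\gamma$ with $|\gamma|\le C$. Also,
$$\sum_lw_l^2\le\mathbf p_Q(x_i)^\top V_Q^{-1}\mathbf p_Q(x_i)\le b_j^2 .$$
The error of the preliminary prediction has three parts:

- The ridge bias is $|\mathbf p_Q(x_i)^\top V_Q^{-1}\gamma|\le Cb_j$.
- The approximation error is at most $Cb_j(1+b_j\sqrt{N_Q})\le Cb_j\sqrt{\ln n}$, by Cauchy–Schwarz and (C.3).
- The noise is Gaussian with variance at most $b_j^2/\varepsilon$.

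Since $\ln n\le1/\varepsilon$, we obtain
$$E|\vartheta_i-f(x_i)|^4\le C\varepsilon^{-2}b_{j_i}^4 .$$
By the deterministic bound, this also holds for points that are covered at no level.

Finally, if $j_i=j<J$, then $i$ is added to a list at level $j+1$. By (C.3), at most $C2^{jd}b_j^{-2}\ln n$ indices have $j_i=j$. At most $N$ indices have $j_i=J$. Summing over levels completes the proof. ∎
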